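\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\ep}{\epsilon}
\newcommand{\GD}{\Gamma_D}
\newcommand{\GN}{\Gamma_N}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[The Calder\'on problem with data on disjoint sets]{The planar Calder\'on problem with Dirichlet and Neumann data on disjoint sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\GD,\GN$ be disjoint nonempty open subsets of the boundary of a simply connected planar domain. Voltages are applied on $\GD$ and currents are measured on $\GN$. We find all pairs $(\GD,\GN)$ for which these data determine a bounded measurable conductivity up to the natural gauge: they are exactly the pairs that interlace along the boundary. For all other pairs, every conductivity lies on a curve of inequivalent conductivities with the same data. If the sets lie in disjoint closed arcs, uniqueness also fails for smooth Schr\"odinger potentials and for the linearized problem. The uniqueness proof compares pairs of quasiregular mappings of large degree through their Stoilow decompositions.
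\end{abstract}
\maketitle

Calder\'on \cite{Ca} asked whether the conductivity of a body can be found from electrical measurements on its boundary. Throughout, $\Omega\subset\R^2$ is a bounded simply connected Lipschitz domain. A \emph{conductivity} is a measurable function $\sigma$ on $\Omega$ with $Q^{-1}\le\sigma\le Q$ for some $Q$. A real function $u\in H^1_{loc}$ is \emph{$\sigma$-harmonic} if $\dv(\sigma\nabla u)=0$. For $f\in H^{1/2}(\partial\Omega)$ let $u_f\in H^1(\Omega)$ be the $\sigma$-harmonic function with trace $f$, and put
$$\Lambda_\sigma(f,h)=\int_\Omega\sigma\nabla u_f\cdot\nabla u_h .$$
When the whole boundary is accessible, the planar problem has a definitive solution.

\begin{theorem}[Astala and P\"aiv\"arinta \cite{AP}, 2006]\label{AP}
If two conductivities on $\Omega$ satisfy $\Lambda_{\sigma_1}=\Lambda_{\sigma_2}$, then $\sigma_1=\sigma_2$ almost everywhere.
\end{theorem}

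Let $\GD,\GN\subset\partial\Omega$ be open and nonempty. We say that $\sigma_1,\sigma_2$ \emph{have the same data} if $\Lambda_{\sigma_1}(f,h)=\Lambda_{\sigma_2}(f,h)$ whenever $f$ is supported in $\GD$ and $h$ in $\GN$. For $\GD=\GN$ and regular coefficients, uniqueness was proved by Imanuvilov, Uhlmann and Yamamoto \cite{IUY1}; see also \cite{GT,IY}. Astala, Lassas and P\"aiv\"arinta \cite{ALP} treat measurable conductivities, given both the Dirichlet-to-Neumann and the Neumann-to-Dirichlet map on an arc.

This paper concerns the case $\GD\cap\GN=\emptyset$. Kenig and Salo \cite{KS} list it among the open partial data problems, and note that its general case is open even after linearization, in every dimension. It has one elementary ambiguity. Call two conductivities \emph{gauge equivalent} if $\sigma_2=\gamma^2\sigma_1$ with $\gamma$ positive and $\sigma_1$-harmonic. For smooth conductivities this says that the Schr\"odinger potentials $\Delta\sqrt{\sigma_j}/\sqrt{\sigma_j}$ coincide. If $\gamma=1$ on $\GD\cup\GN$, the data do not change. So the problem takes the following form.

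\begin{question}\label{Q}
For which disjoint sets $\GD,\GN$ do the data determine the conductivity up to gauge equivalence?
\end{question}

The closest earlier results go in opposite directions. Imanuvilov, Uhlmann and Yamamoto \cite{IUY2} used Carleman estimates to prove uniqueness for sufficiently smooth potentials when the two sets consist of alternating arcs. Daud\'e, Kamran and Nicoleau \cite{DKN1,DKN2} identified the Riemannian analogue of the gauge above. They also built counterexamples on cylinders, with the two sets on different boundary components, by separating variables and using isospectral one-dimensional potentials.

We answer Question \ref{Q} completely, at the regularity of Theorem \ref{AP}. Say that $\GD,\GN$ \emph{interlace} if there are $a,a'\in\GD$ and $b,b'\in\GN$ lying on $\partial\Omega$ in the cyclic order $a,b,a',b'$.

\begin{theorem}\label{T}
Let $\GD,\GN\subset\partial\Omega$ be disjoint, open and nonempty.
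\begin{enumerate}
\item[(i)] Suppose they interlace. Two conductivities have the same data if and only if $\sigma_2=\gamma^2\sigma_1$, where $\gamma$ is positive and $\sigma_1$-harmonic and, for some constant $c>0$, has boundary values $c$ on $\GD$ and $1/c$ on $\GN$.
\item[(ii)] Suppose they do not interlace. For every conductivity $\sigma$ there are conductivities $\sigma_\ep$, $|\ep|<\ep_0$, with $\|\sigma_\ep-\sigma\|_\infty\le C|\ep|$, which all have the same data and no two of which are gauge equivalent. If $\GD,\GN$ lie in disjoint closed arcs, $\partial\Omega$ is smooth and $\sigma\in C^\infty(\overline\Omega)$, then one can take $\sigma_\ep\in C^\infty(\overline\Omega)$.
\end{enumerate}
\end{theorem}

Part (i) needs no smoothness of the conductivities and no knowledge of them at the boundary. Part (ii) shows that alternation is necessary, and that the failure is not confined to conductivities with a symmetry. It also gives a negative answer to the Schr\"odinger and linearized versions of the problem in \cite{KS}.

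\begin{corollary}\label{C}
Let $\partial\Omega$ be smooth and let $\GD,\GN$ lie in disjoint closed arcs. There are arbitrarily small nonzero $q\in C^\infty(\overline\Omega)$ such that $-\Delta+q$ and $-\Delta$ give the same Neumann data on $\GN$ for all Dirichlet data supported in $\GD$. Moreover, some nonzero function in $C^\infty(\overline\Omega)$ is orthogonal to every product $u_fu_h$ of harmonic functions with $f\in C_c^\infty(\GD)$ and $h\in C_c^\infty(\GN)$.
\end{corollary}

When the sets do not interlace but their closures touch, our examples need not be continuous at two boundary points. We do not decide uniqueness within the smaller class of smooth conductivities for such pairs.

The method comes from Lorent's work \cite{Lo} on the rigidity of pairs of quasiregular mappings. There each mapping is written in Stoilow form $\phi\circ w$. Stability of the Beltrami equation shows that the two quasiconformal factors are close, and the problem becomes a comparison of the derivatives of the holomorphic factors. We use this scheme for pairs of mappings that share their poles and half of their branch points, in place of the symmetric part of the gradient.

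\section{Proof Sketch}

For $f,h$ with disjoint supports one has
\begin{equation}\label{kernel}
\Lambda_\sigma(f,h)=-\iint f(a)h(b)N(a,b)\,d\omega(a)\,d\omega(b),
\end{equation}
where $\omega$ is elliptic measure and $N$ is the Na\"{\i}m kernel (see \cite{Do} and Section \ref{prelim}). The data give $N$ on $\GD\times\GN$, up to a factor in each variable. We want to extend this knowledge to all pairs of boundary points and then apply Theorem \ref{AP}.

\subsection{Constant conductivity}
In the upper half plane, $N$ is $(a-b)^{-2}$ up to such factors. Suppose we can apply voltages near $\infty$ and measure currents near $0$ and $1$. Combine $n+1$ point sources so that the current has $k$ zeros near $0$ and $n-k$ zeros near $1$. The coefficients can be computed from the data. On the unobserved interval $(0,1)$ the current is, to exponential order, the Bernstein polynomial $x^k(1-x)^{n-k}$, which concentrates at $k/n$. Expanding other currents in this basis therefore reveals their ratios on $(0,1)$.

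\subsection{The general case}
For two measurable conductivities with the same data, these combinations give a pair of quasiregular mappings of the sphere of degree $n+1$. Their holomorphic factors are rational, and we can locate all the critical points. Both quasiconformal factors tend to the identity as $n\to\infty$, so the Bernstein asymptotics persist (Lemma \ref{asym}). This lets us fill a gap between two observed arcs (Lemma \ref{hull}) and continue from an observed arc up to a source (Lemma \ref{cont}). For interlacing sets the two operations reach every pair of points.

\begin{proposition}\label{P}
If $\GD,\GN$ interlace and $\sigma_1,\sigma_2$ have the same data, then there is $\kappa\in C(\partial\Omega)$ such that $N_1(a,b)=e^{\kappa(a)+\kappa(b)}N_2(a,b)$ for all $a\ne b$.
\end{proposition}

Several ingredients have precedents. Lemma \ref{log} is a local form of the subexponential growth theorem \cite[Theorem 7.2]{AP}, with a different proof. Lemma \ref{signs} is the total positivity that Ingerman and Morrow \cite{IM} proved for regular conductivities. Lemmas \ref{hull} and \ref{cont} are modelled on the classical treatments of the Hausdorff moment problem and of absolutely monotone functions \cite{Wi}.

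\subsection{Sets that do not interlace}
Now there are two gaps between the sets, possibly single points. We take a solution with boundary data in each gap and apply the associated double Moutard transformation. This transformation is classical; see \cite{TT}, and \cite{GN} for the conductivity equation. What we observe is that, for this choice of solutions, it preserves the data.

\section{Preliminaries}\label{prelim}

The problem is invariant under conformal and anticonformal maps. So we may take $\Omega$ to be the disc $\D$ or the upper half plane $\HH$, and we transport all objects between them. On $\D$ it suffices to use smooth $f,h$, by density. We write $X\approx Y$ if $X/Y$ is bounded above and below by positive constants.

\subsection{Boundary behaviour of solutions}
Let $G$ be the Green function of $\sigma$ in $\D$, let $g=G(\cdot,0)$, and let $\omega$ be elliptic measure at $0$. For a short arc $I$ with centre $\zeta$ put $z_I=(1-|I|)\zeta$. We use the following results from \cite{CFMS}; see also \cite[Chapter 1]{Ke}.

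\begin{enumerate}
\item[(B1)] If $u$ is $\sigma$-harmonic near an open arc and vanishes continuously on it, then $u/g$ extends to the arc, with local H\"older norms controlled by $\sup|u|$. We denote its boundary values by $u^\flat$. If $u>0$ near the arc, then $u^\flat>0$. If $u>0$ in $\D$ and $u=0$ on $2I$, then $u^\flat\approx u(z_I)/g(z_I)$ on $I$.
\item[(B2)] For $a\in\partial\D$ the limit $K_a=\lim_{y\to a}G(\cdot,y)/g(y)$ exists. It is positive and $\sigma$-harmonic, and vanishes on $\partial\D\setminus\{a\}$. Each positive $\sigma$-harmonic function equals $\int K_a\,d\nu(a)$ for a unique measure $\nu$. The bounded $\sigma$-harmonic functions are the integrals $\int K_af(a)\,d\omega(a)$ with $f\in L^\infty(\omega)$. Such an integral has nontangential limit $f$ at $\omega$-almost every point, and attains $f$ continuously where $f$ is continuous.
\item[(B3)] $\omega(I)\approx g(z_I)\approx 1/K_a(z_I)$ for $a\in I$.
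\end{enumerate}

Define $N(a,b)=K_a^\flat(b)$ for $a\neq b$. By (B1) in each variable, this is the boundary value of $G(x,y)/(g(x)g(y))$, so $N$ is positive, continuous and symmetric. By (B1), (B3) and Harnack's inequality,
\begin{equation}\label{size}
N\approx\frac1{\omega(I)\omega(I')}\text{ on }I\times I'\quad\text{if }|I|=|I'|\le\operatorname{dist}(I,I')\le3|I|,
\end{equation}
with distance measured along the circle.

\subsection{The Stoilow decomposition and the Beltrami equation}
The facts in this subsection are in \cite[Chapters 3--5 and 16]{AIM}. The \emph{conjugate} $v$ of a $\sigma$-harmonic function $u$ is defined up to a constant by $dv=-\sigma\,{*du}$, that is,
\begin{equation}\label{CR}
\bar\partial v+i\sigma\bar\partial u=0 .
\end{equation}
The mapping $F=v+iu$ is $Q$-quasiregular. If $u$ vanishes on an interval of $\partial\HH$, then $F$ extends across it by $F(\bar z)=\overline{F(z)}$, and (\ref{CR}) holds with $\sigma$ extended evenly. If $u$ vanishes on all of $\partial\HH$ except for a finite set $Z$, we obtain the \emph{Stoilow decomposition}
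$$F=\phi\circ w .$$
Here $w$ is a $Q$-quasiconformal homeomorphism of the sphere that fixes $0,1,\infty$ and preserves $\HH$, and $\phi$ is holomorphic off $w(Z)$ and real on the real line. The family of all such $w$ is compact for uniform convergence in the spherical metric.

Let $\mathcal C$ and $\mathcal S$ be the Cauchy and Beurling transforms. Given $k<1$, fix $q>2$ with $k\|\mathcal S\|_{L^q\to L^q}<1$. Suppose $\mu$ and $b\in L^q$ vanish outside a disc $D$ and $|\mu|\le k$. Then $\beta=\mathcal C(I-\mu\mathcal S)^{-1}b\in W^{1,q}_{loc}$ satisfies
\begin{equation}\label{bel}
\bar\partial\beta=\mu\,\partial\beta+b,\qquad\|\beta\|_\infty\le C(k,D)\|b\|_q .
\end{equation}
For $b=\mu$ the map $z+\beta(z)$ is a homeomorphism, the \emph{principal solution}. Every $H^1_{loc}$ solution of $\bar\partial H=\mu\,\partial H$ is a holomorphic function of it.

\subsection{Currents and gauge transformations}

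\begin{lemma}\label{flux}
Let $u$ be $\sigma$-harmonic near an open arc and vanish on it. Then $dv=u^\flat d\omega$ along the positively oriented arc. Moreover (\ref{kernel}) holds for smooth $f,h$ with disjoint supports.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{flux}]
By Stokes' theorem, the distribution $dv$ acts on a smooth $h$ supported near the arc by $h\mapsto-\int\sigma\nabla u\cdot\nabla h$. For $u=g$ this is $\omega$, by Green's representation formula. If $u\ge0$ near a boundary point, then $dv\ge0$ there: test the equation with $h\min(u/\ep,1)$, where $h\ge0$, and let $\ep\to0$. Apply this near any point $\zeta$ of the arc to $u-(u^\flat(\zeta)-\ep)g$ and to $(u^\flat(\zeta)+\ep)g-u$. It follows that $dv=u^\flat d\omega$. Finally, $u_f^\flat=\int f(a)N(a,\cdot)\,d\omega(a)$ off the support of $f$, which gives (\ref{kernel}).
\end{proof}

Thus two conductivities have the same data exactly when
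\begin{equation}\label{same}
N_1\,\omega_1\otimes\omega_1=N_2\,\omega_2\otimes\omega_2\quad\text{on }\GD\times\GN .
\end{equation}

\begin{lemma}\label{gauge}
Let $\gamma=\int K_a\gamma^*(a)\,d\omega(a)$ with $\gamma^*\approx1$, and let $\tilde\sigma=\gamma^2\sigma$. The $\tilde\sigma$-harmonic functions are the quotients $u/\gamma$ with $u$ $\sigma$-harmonic, and
$$\tilde N\,\tilde\omega\otimes\tilde\omega=N\,(\gamma^*\omega)\otimes(\gamma^*\omega).$$
\end{lemma}

\begin{proof}[Proof of Lemma \ref{gauge}]
We have $\gamma\approx1$, and $\dv(\tilde\sigma\nabla(u/\gamma))=\gamma\dv(\sigma\nabla u)$ weakly. This gives the first claim. Together with the maximum principle it also gives $\tilde G(x,y)=G(x,y)/(\gamma(x)\gamma(y))$. Hence $\tilde K_a=\gamma(0)K_a/\gamma$ and $\tilde N=\gamma(0)^2N$. The identity $1=\int\tilde K_a\,d\tilde\omega$ becomes $\gamma=\gamma(0)\int K_a\,d\tilde\omega$, so $\gamma(0)\tilde\omega=\gamma^*\omega$ by (B2).
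\end{proof}

\section{Lemmas for Theorem \ref{T}}

\subsection{Quasiregular mappings of large degree}
In this subsection $\sigma$ is a fixed conductivity on $\HH$.

\begin{lemma}\label{log}
Let $F_n=v_n+iu_n$ be solutions of (\ref{CR}) without zeros in a disc $D$. Suppose that $n^{-1}\log F_n-c_n\to L$ uniformly on $D$ along a sequence $n\to\infty$, for some constants $c_n$. Then $L$ is holomorphic.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{log}]
After shrinking $D$ we may assume that $L$ is bounded. Let $\tau\in C^\infty(\overline D)$ satisfy $Q^{-1}\le\tau\le Q$, and put $H_n=v_n+i\tau u_n$. The numbers $H_n$ and $F_n$ lie in the same quadrant and have comparable moduli. So we can choose the branch of $\log H_n$ with $|\log H_n-\log F_n|\le C(Q)$. By (\ref{CR}),
$$\bar\partial H_n=i(\tau-\sigma)\bar\partial u_n+iu_n\bar\partial\tau,\qquad
\partial H_n=i(\tau+\sigma)\partial u_n+iu_n\partial\tau .$$
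Since $|\bar\partial u_n|=|\partial u_n|$, it follows that $\bar\partial\log H_n=\mu_n\partial\log H_n+b_n$, where
$$|\mu_n|\le\frac{|\tau-\sigma|}{\tau+\sigma}\le\frac{Q^2-1}{Q^2+1},\qquad|b_n|\le Q|\nabla\tau| .$$
Extend $\mu_n,b_n$ by zero. Let $\beta_n$ be given by (\ref{bel}), and let $\hat w_n$ be the principal solution for $\mu_n$. Then $\log H_n-\beta_n=\Phi_n\circ\hat w_n$ with $\Phi_n$ holomorphic, and
$$\|\hat w_n-\mathrm{id}\|_\infty\le C\|\tau-\sigma\|_{L^q(D)},\qquad\|\beta_n\|_\infty\le C\|\nabla\tau\|_\infty,$$
where $C$ and $q$ do not depend on $n$ or $\tau$.

Given $\ep>0$, fix $\tau$ so that the first bound is at most $\ep$. The holomorphic functions $\Psi_n=n^{-1}\Phi_n-c_n$ satisfy $\Psi_n\circ\hat w_n\to L$ uniformly. So for large $n$ they are bounded by $1+\sup|L|$ on $\hat w_n(D)$, which contains every point of $D$ at distance more than $\ep$ from $\partial D$. For $D'\Subset D$ and small $\ep$, Cauchy's estimate gives $|\Psi_n-\Psi_n\circ\hat w_n|\le C'\ep$ on $D'$, with $C'$ independent of $\ep$. Hence $L$ is a uniform limit of holomorphic functions on $D'$.
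\end{proof}

\begin{lemma}\label{signs}
Let $a_0<\dots<a_n$ be real, let $u=\sum c_lK_{a_l}$ with $c\ne0$, and let $\phi\circ w$ be the Stoilow decomposition of $v+iu$. Then
$$\phi'(x)=\sum_{l=0}^n\frac{d_l}{(w(a_l)-x)^2},\qquad\operatorname{sign}d_l=\operatorname{sign}c_l,$$
and $\operatorname{sign}u^\flat=\operatorname{sign}\phi'\circ w$ on $\R\setminus\{a_0,\dots,a_n\}$. The number of zeros of $u^\flat$ in $(-\infty,a_0)$ is at most the number of sign changes of $(c_l)$, and so at most $n$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{signs}]
First let $u=K_a$. Then $\operatorname{Im}\phi$ is positive and harmonic in $\HH$ and vanishes on the boundary except at $w(a)$. So $\phi$ is a M\"obius automorphism of $\HH$ with pole $w(a)$. The corresponding mapping $F_a$ is therefore a quasiconformal homeomorphism of the sphere, and $F_a(x)\to+\infty$ as $x\uparrow a$.

In general $F-c_lF_{a_l}$ is bounded near $a_l$. If $c_l\ne0$, then $F$ tends to $\infty$ at $a_l$ and has winding number $-1$ around it. Hence $\phi$ is rational with simple poles, $\phi(x)=d+\sum d_l/(w(a_l)-x)$. The limit as $x\uparrow a_l$ gives the sign of $d_l$.

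Let $x$ be real and different from the $a_l$. By (B1), $\pm u^\flat(x)>0$ if and only if $\pm u>0$ in $\HH$ near $x$. Since $u=\operatorname{Im}\phi\circ w$, this holds if and only if $\pm\phi'(w(x))>0$.

It remains to recall the rule of signs. If $x_0<\dots<x_n$, $p\ge1$ and $(d_l)$ has $S$ sign changes, then $\sum d_l(x_l-x)^{-p}$ has at most $S$ zeros in $(-\infty,x_0)$. This is clear for $S=0$. Otherwise choose $y$ between two of the $x_l$ at a sign change, multiply the sum by $(y-x)^p$ and differentiate. The result is $p(y-x)^{p-1}\sum d_l(y-x_l)(x_l-x)^{-p-1}$, whose coefficients have $S-1$ sign changes. Rolle's theorem and induction finish the proof.
\end{proof}

Fix real sequences with
\begin{equation}\label{nodes}
b_1<b_2<\dots<0<1<\dots<b_2'<b_1'<a_0<a_1<\cdots,
\end{equation}
such that $b_i\to0$, $b_i'\to1$ and $a_l\to\infty$. For $0\le k\le n$, choose a nonzero $u_{n,k}$ in the span of $K_{a_0},\dots,K_{a_n}$ such that
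\begin{equation}\label{zeros}
u_{n,k}^\flat=0\quad\text{at }b_1,\dots,b_k\text{ and at }b_1',\dots,b'_{n-k}.
\end{equation}
By Lemma \ref{signs} there are no other zeros in $(-\infty,a_0)$. Hence $u_{n,k}$ is unique up to a factor, and we choose its sign so that $u^\flat_{n,k}>0$ on $[0,1]$. Its coefficients are nonzero and alternate in sign. Put
$$\psi_s(x)=s\log x+(1-s)\log(1-x).$$

\begin{lemma}\label{asym}
For nondegenerate closed intervals $I,I'\subset(0,1)$, as $n\to\infty$ and uniformly in $k$,
$$\frac1n\log\frac{\int_Iu_{n,k}^\flat\,d\omega}{\int_{I'}u_{n,k}^\flat\,d\omega}=\max_I\psi_{k/n}-\max_{I'}\psi_{k/n}+o(1).$$
\end{lemma}

\begin{proof}[Proof of Lemma \ref{asym}]
Let $k=k(n)$, and let $F_n=\phi_n\circ w_n$ be the Stoilow decomposition associated with $u_{n,k}$. By compactness it suffices to argue along a subsequence on which $k/n\to s\in[0,1]$ and $w_n\to w$. Extend $\psi_s$ holomorphically to $\Pi=\C\setminus((-\infty,0]\cup[1,\infty))$.

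\emph{Step 1.} We have $\phi_n'=C_ne^{n\Xi_n}$, where $C_n>0$ and $\Xi_n\to\psi_s$ locally uniformly in $\Pi$.

\emph{Proof of Step 1.} Put $x_l=w_n(a_l)$. The $d_l$ alternate in sign, so $\phi_n'$ has a zero $y_l\in(x_{l-1},x_l)$ for each $l=1,\dots,n$. It has $n$ further zeros by (\ref{zeros}), and its numerator has degree at most $2n$. Therefore
$$\phi_n'(x)=C_n\prod_{i\le k}\bigl(x-w_n(b_i)\bigr)\prod_{i\le n-k}\bigl(w_n(b_i')-x\bigr)\,\frac{\prod_{l=1}^n(1-x/y_l)}{\prod_{l=0}^n(1-x/x_l)^2}.$$
The principal logarithms of the linear factors are uniformly bounded on compact subsets of $\Pi$. By equicontinuity, $w_n(b_i)\to0$, $w_n(b_i')\to1$ and $x_l,y_l\to\infty$ as $i,l\to\infty$, uniformly in $n$. Averaging the logarithms proves the claim.

\emph{Step 2.} The limit $w$ is the identity.

\emph{Proof of Step 2.} Fix $\zeta\in\HH$ and put $t_0=\psi_s(\zeta)$. We have $\psi_s'(\zeta)=(s-\zeta)/(\zeta(1-\zeta))\ne0$. So for some $r>0$ and all large $n$, the function $\Xi_n$ has a local inverse $\chi_n$ near $\overline{B(t_0,3r)}$, and $\chi_n$ converges to the local inverse of $\psi_s$. Put $t_*=t_0-2r$. For $|t-t_0|<r$, integration by parts along the segment from $t_*$ to $t$ gives
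$$\phi_n(\chi_n(t))-\phi_n(\chi_n(t_*))=C_n\int_{t_*}^te^{n\theta}\chi_n'(\theta)\,d\theta=\frac{C_n}ne^{nt}\bigl(\chi_n'(t)+O(1/n)\bigr).$$
Thus $\hat F_n=F_n-\phi_n(\chi_n(t_*))$ is a solution of (\ref{CR}) without zeros in a fixed disc about $w^{-1}(\zeta)$. On that disc $n^{-1}\log\hat F_n-n^{-1}\log C_n\to\psi_s\circ w$ uniformly. By Lemma \ref{log}, $\psi_s\circ w$ is holomorphic there, and hence so is $w$. So $w$ is a conformal automorphism of $\HH$ fixing $0,1,\infty$.

To conclude, Lemma \ref{flux} gives $\int_Iu^\flat_{n,k}\,d\omega=\int_{w_n(I)}\phi_n'\,dx$. By Steps 1 and 2 this equals $C_n\exp(n\max_I\psi_s+o(n))$, and the same holds for $I'$.
\end{proof}

\subsection{Pairs of conductivities}
For two conductivities put
$$\ell=\log(N_1/N_2),\qquad\delta_{a,a'}(x)=\ell(a,x)-\ell(a',x)\quad(x\ne a,a').$$
Given points $a_l$, positive constants $\lambda_l$ and a finitely supported real sequence $c$, we write
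$$T_1c=\sum c_lN_1(a_l,\cdot),\qquad T_2c=\sum c_l\lambda_lN_2(a_l,\cdot).$$
Lemmas \ref{signs} and \ref{asym} apply to both of these functions.

\begin{lemma}\label{hull}
Let $A$ be an open arc, $[b,b']$ a closed arc disjoint from $\overline A$, and $E$ a neighbourhood of $\{b,b'\}$ disjoint from $A$. If $\delta_{a,a'}$ is constant on $E$ for all $a,a'\in A$, then each of these functions is constant on $E\cup[b,b']$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{hull}]
Fix two points $a_0,a_1\in A$. After a M\"obius map and relabelling, $[b,b']=[0,1]$ and $[a_0,\infty]\subset A$, with $1<a_0<a_1<\infty$. Complete these to sequences (\ref{nodes}) with $b_i,b_i'\in E$. Let $\log\lambda_l$ be the value of $\delta_{a_l,a_0}$ on $E$. Then $T_1c=e^{\ell(a_0,\cdot)}T_2c$ on $E$ for every $c$. Since $0\in E$, there is a single vector $p_{n,k}\in\R^{n+1}$ for which both $T_1p_{n,k}$ and $T_2p_{n,k}$ have the zeros (\ref{zeros}) and are positive on $[0,1]$.

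\emph{Step 1.} For $n\ge1$ we have
$$p_{0,0}=\sum_ke_{n,k}p_{n,k},\qquad p_{1,1}=\sum_kr_{n,k}e_{n,k}p_{n,k},$$
where $e_{n,k}>0$ and $0\le r_{n,0}\le\dots\le r_{n,n}\le r_{1,1}$.

\emph{Proof of Step 1.} By Lemma \ref{signs}, the vectors $c\in\R^{n+2}$ for which $T_1c$ vanishes at the points in (\ref{zeros}) form a plane. It contains $p_{n,k}$ and is spanned by $p_{n+1,k}$ and $p_{n+1,k+1}$. Thus
$$p_{n,k}=\alpha_{n,k}p_{n+1,k}+\beta_{n,k}p_{n+1,k+1}.$$
Applying $T_1$ and evaluating at $b_{k+1}$ gives $\alpha_{n,k}>0$. Evaluating at $b'_{n+1-k}$ gives $\beta_{n,k}>0$. Iterating this relation produces both expansions, starting from $r_{1,0}=0<r_{1,1}$. At each stage $r_{n+1,0}=r_{n,0}$, $r_{n+1,n+1}=r_{n,n}$, and every other $r_{n+1,k}$ is a convex combination of $r_{n,k-1}$ and $r_{n,k}$. The inequalities follow by induction.

For a closed interval $I\subset(0,1)$ and $j=1,2$ define
$$\pi^j_{n,k}(I)=e_{n,k}\frac{\int_IT_jp_{n,k}\,d\omega_j}{\int_IT_jp_{0,0}\,d\omega_j}.$$
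These numbers are positive, and their sum over $k$ is $1$.

\emph{Step 2.} Let $0<t<1$. If $I\subset(0,t)$, then $\sum_{k\ge tn}\pi^j_{n,k}(I)\to0$. If $I\subset(t,1)$, then $\sum_{k\le tn}\pi^j_{n,k}(I)\to0$.

\emph{Proof of Step 2.} In the first case choose $I'$ strictly between $I$ and $t$. For $s\ge t$ we have $\psi_s'\ge\psi_t'>0$ on $(0,t)$. By Lemma \ref{asym} there is $c>0$ such that $\pi^j_{n,k}(I)\le e^{-cn}\pi^j_{n,k}(I')$ for all large $n$ and all $k\ge tn$. Now sum over $k$. The second case is symmetric.

Put $R_j=T_jp_{1,1}/T_jp_{0,0}$. By Step 1, the number $R_j(I)=\sum_kr_{n,k}\pi^j_{n,k}(I)$ is a weighted average of $R_j$ over $I$, and it does not depend on $n$. For $I\subset(0,t)$, $I'\subset(t,1)$ and any $i,j\in\{1,2\}$, the two steps give
$$R_i(I)\le r_{n,\lfloor tn\rfloor}+o(1)\le R_j(I')+o(1).$$
Let $n\to\infty$ and then shrink both intervals to $t$. By continuity, $R_1(t)=R_2(t)$. The second entry of $p_{1,1}$ is nonzero, so this says that $\delta_{a_1,a_0}(t)=\log\lambda_1$.
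\end{proof}

\begin{lemma}\label{cont}
Let $A$ be an open arc and $[b,a_*]$ a closed arc disjoint from $\overline A$, with either orientation. Let $E$ be a neighbourhood of $b$ disjoint from $A\cup\{a_*\}$. Suppose that, for all $a,a'\in A$, the function $\delta_{a,a'}$ is constant on $E\cup[b,a_*)$ and $\delta_{a_*,a}$ is constant on $E$. Then $\delta_{a_*,a}$ is constant on $E\cup[b,a_*)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{cont}]
Using a M\"obius map, and a reflection if necessary, send $b$ to $0$, an arbitrary point of $(b,a_*)$ to $1$, and a point of $A$ to $\infty$. It is enough to prove constancy on $E\cup(0,1)$. Choose sequences (\ref{nodes}) with $a_0=a_*$, $a_l\in A$ for $l\ge1$, and $b_i\in E$. Let $\log\lambda_l$ be the value of $\delta_{a_l,a_1}$ on $E$, and put $\theta=e^{\ell(a_1,\cdot)}$. Then
\begin{equation}\label{match}
N_1(a_l,\cdot)=\lambda_l\,\theta\,N_2(a_l,\cdot)
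\end{equation}
on $E$ for all $l\ge0$, and on $(0,1)$ for $l\ge1$. We must prove (\ref{match}) on $(0,1)$ for $l=0$.

Let $p_n\in\R^{n+1}$ be the vector with first entry $1$ for which $T_1p_n$, and hence $T_2p_n$, vanishes at $b_1,\dots,b_n$. Put $b_0=-\infty$. By Lemma \ref{signs}, $T_jp_n$ has no zero in $(b_n,a_0)$ and is positive near $a_0$, so it is positive on that interval. The function $T_j(p_n-p_{n+1})$ involves only the $n+1$ poles $a_1,\dots,a_{n+1}$. It vanishes at $b_1,\dots,b_n$ and is positive at $b_{n+1}$, so it too is positive on $(b_n,a_0)$. Hence
$$0<T_jp_n\le T_jp_0\quad\text{on }[0,1].$$
Apply Lemma \ref{asym} with $k=n$ and with $I'$ to the right of $I$. It shows that $\int_IT_jp_n\,d\omega_j\to0$ for every closed interval $I\subset(0,1)$.

On $(0,1)$ the continuous function $R=N_1(a_0,\cdot)-\lambda_0\theta N_2(a_0,\cdot)$ equals $T_1p_n-\theta T_2p_n$ for every $n$. Therefore $\int_IR\,d\omega_1\le0\le\int_IR\,d\omega_2$ for all such $I$. Both measures charge every interval, so $R=0$.
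\end{proof}

\subsection{Proof of Proposition \ref{P} completed}
By (\ref{same}), for arcs $I\subset\GD$ and $J\subset\GN$,
$$\omega_2(I)\omega_2(J)=\iint_{I\times J}e^\ell\,d\omega_1\,d\omega_1 .$$
Apply this to the four products formed from two arcs in $\GD$ and two in $\GN$, and shrink the arcs to points. We find that $\delta_{a,a'}$ is constant on $\GN$ for all $a,a'\in\GD$.

Choose open arcs $A_1,B_1,A_2,B_2$ in this cyclic order, with disjoint closures, such that $A_i\subset\GD$ and $B_i\subset\GN$. Let $U_i$ be the open arc consisting of $B_1$, $B_2$ and the part of the circle between them that contains $A_i$. Then $U_1\cup U_2$ is the whole circle.

\emph{Step 1.} For $a,a'\in A_2$, the function $\delta_{a,a'}$ is constant on its whole domain.

\emph{Proof of Step 1.} By Lemma \ref{hull} it is constant on $U_1$. The same lemma shows that $\delta_{y,y'}$ is constant on $U_2$ for $y,y'\in A_1$. Fix $y\in A_1$ and apply Lemma \ref{cont} with $A=A_1$ and $a_*=a$, once with $E=B_1$ and once with $E=B_2$. Since $\delta_{a,y}$ has the same value on $B_1$ and $B_2$, it is constant on $U_2\setminus\{a\}$. The same holds with $a'$ in place of $a$. So $\delta_{a,a'}=\delta_{a,y}-\delta_{a',y}$ is constant on $U_2\setminus\{a,a'\}$, and this set meets $U_1$.

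\emph{Step 2.} Every $\delta_{a,a'}$ is constant on its whole domain.

\emph{Proof of Step 2.} Let $a\in A_2$ and $a_*\notin A_2$. For $x,x'\in A_2\setminus\{a\}$, the symmetry of $\ell$ and Step 1 give
$$\delta_{a_*,a}(x)-\delta_{a_*,a}(x')=\delta_{x,x'}(a_*)-\delta_{x,x'}(a)=0 .$$
Take an arc $A\Subset A_2$ containing $a$. Apply Lemma \ref{cont} twice, starting from a point $b\in A_2\setminus\overline A$ on each side of $A$. This shows that $\delta_{a_*,a}$ is constant everywhere. The case of two points outside $A_2$ follows by subtraction and continuity.

Now put $\kappa(a)=\frac12(\ell(a,x)+\ell(a,y)-\ell(x,y))$, with $a,x,y$ distinct. By Step 2 this does not depend on $x$ or $y$. So $\kappa$ is continuous and $\kappa(a)+\kappa(b)=\ell(a,b)$. \qed

\section{Proof of Theorem \ref{T}}

\subsection{Interlacing sets}
We work in $\D$. If $\sigma_2=\gamma^2\sigma_1$ as in (i), then (\ref{same}) follows from (B2) and Lemma \ref{gauge}. Conversely, suppose that the data agree. Take $\kappa$ from Proposition \ref{P} and put $\nu=e^{-\kappa}\omega_2$. Then
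\begin{equation}\label{off}
N_2\,\omega_2\otimes\omega_2=N_1\,\nu\otimes\nu\quad\text{off the diagonal.}
\end{equation}

\emph{Step 1.} We have $\nu=\gamma^*\omega_1$ with $\gamma^*\approx1$.

\emph{Proof of Step 1.} Put $\rho(I)=\nu(I)/\omega_1(I)$. Since $\kappa$ is bounded, (\ref{size}) for the two conductivities gives $\rho(I)\rho(I')\approx1$ for the pairs of arcs considered there. Any short arc $I$ belongs to a triple $I,I',I''$ in which all three pairs are of this kind. Multiplying the two relations that contain $I$ and dividing by the third gives $\rho(I)\approx1$, which proves the claim.

Let $\gamma$ be the bounded $\sigma_1$-harmonic function with boundary values $\gamma^*$, and put $\tilde\sigma=\gamma^2\sigma_1$.

\emph{Step 2.} We have $\Lambda_{\tilde\sigma}=\Lambda_{\sigma_2}$.

\emph{Proof of Step 2.} The difference $B$ is a bounded symmetric bilinear form on $H^{1/2}(\partial\D)$, and $B(1,\cdot)=0$. By (\ref{kernel}), (\ref{off}) and Lemma \ref{gauge}, its Schwartz kernel is supported on the diagonal. Such a form is a finite sum $B(f,h)=\sum_j\langle\Theta_j,f^{(j)}h\rangle$, where the $\Theta_j$ are distributions on the circle \cite[Theorem 5.2.3]{Ho}. Take $f=e^{in\theta}$ and $h=e^{-in\theta}\varphi$ with $\varphi$ smooth. Boundedness gives $\sum_j(in)^j\langle\Theta_j,\varphi\rangle=O(n)$, so $\Theta_j=0$ for $j\ge2$. From $B(1,\cdot)=0$ we get $\Theta_0=0$. Symmetry now gives $2in\langle\Theta_1,\varphi\rangle=\langle\Theta_1,\varphi'\rangle$ for all $n$, so $\Theta_1=0$.

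By Theorem \ref{AP}, $\sigma_2=\gamma^2\sigma_1$. Comparing (\ref{same}) with (\ref{off}) shows that $\gamma^*(a)\gamma^*(b)=1$ for $\omega_1\otimes\omega_1$-almost every $(a,b)\in\GD\times\GN$. So $\gamma^*$ equals a constant $c$ on $\GD$ and $1/c$ on $\GN$. By (B2), $\gamma$ attains these values continuously. This proves (i).

\subsection{Sets that do not interlace}\label{sep}
Cut $\partial\Omega$ at a point of $\GN$, and let $\Gamma_+$ be the smallest open arc that contains $\GD$ and avoids this point. Since the sets are open and do not interlace, $\GN$ misses $\overline{\Gamma_+}$. So $\partial\Omega$ is the disjoint union of open arcs $\Gamma_+\supset\GD$, $\Gamma_-\supset\GN$ and two closed gaps $J_1,J_2$ between them. We use one of two configurations.

\begin{enumerate}
\item[(a)] In general, take the gaps to be points. Work in $\HH$ with $\Gamma_-=(-\infty,0)$, $J_1=\{0\}$ and $J_2=\{\infty\}$. Put $\xi=K_0$ and $\eta=K_\infty$.
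\item[(b)] For the last statement of (ii), take the gaps to be nondegenerate arcs. Let $\xi,\eta$ be $\sigma$-harmonic, with smooth, nonnegative, nonzero boundary values supported in the interiors of $J_1,J_2$ respectively.
\end{enumerate}

Write $\{u,u'\}=\sigma\,{*}(u\,du'-u'\,du)$. If $u,u'$ are $\sigma$-harmonic, this form is closed, and we write $[u,u']$ for a primitive. Note that $[u,1]$ is the conjugate of $u$. By Meyers' estimate \cite{Me}, solutions are locally in $W^{1,q}$ for some $q>2$, up to any arc on which their boundary values are smooth. So the primitives are continuous up to such arcs. On an arc where both $u$ and $u'$ vanish, $[u,u']$ is constant, because the form $\{u,u'\}$ of the odd extensions changes sign under reflection.

Normalize $[\xi,\eta]=0$ on $\Gamma_-$. For a $\sigma$-harmonic $u$ and a choice of primitives, put
$$m=1+\ep[\xi,\eta],\qquad\tilde u=u+\frac\ep m\bigl([\eta,u]\,\xi-[\xi,u]\,\eta\bigr).$$
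Let $\varrho$ be the result for $u=1$, using conjugates $v_\xi=[\xi,1]$ and $v_\eta=[\eta,1]$. In case (a) we normalize these by $v_\xi(\infty)=v_\eta(0)=0$. Define
$$\sigma_\ep=\varrho^2\sigma .$$

\emph{Step 1.} We have $|m-1|+|\varrho-1|\le C|\ep|$ for small $\ep$.

\emph{Proof of Step 1.} In case (b) all the functions involved are smooth on $\overline\Omega$, so the estimate holds and $\sigma_\ep\in C^\infty(\overline\Omega)$.

In case (a), let $X(r)$ and $Y(r)$ be the suprema of $|v_\xi+i\xi|$ and $|v_\eta+i\eta|$ over $\mathcal A_r=\{r/2<|z|<2r\}$. By the proof of Lemma \ref{signs}, these mappings are $Q$-quasiconformal homeomorphisms of the sphere preserving $\HH$ and $\{0,\infty\}$. Rescaling and compactness give $X(r)\approx\xi(ir)$ and $Y(r)\approx\eta(ir)$. For small $r$, (B3) gives $\xi(ir)\approx1/g(ir)$ and (B1) gives $\eta(ir)\approx g(ir)$. For large $r$ the roles are exchanged. Hence
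\begin{equation}\label{XY}
X(r)Y(r)\le C\quad\text{for all }r>0 .
\end{equation}
If $u,u'$ vanish on $\R\cap\mathcal A_r$ and $[u,u'](-r)=0$, the rescaled estimates of Meyers and Morrey give
\begin{equation}\label{osc}
|[u,u']|\le C\sup_{\mathcal A_r}|u|\,\sup_{\mathcal A_r}|u'|\quad\text{on }\HH\cap\{|z|=r\}.
\end{equation}
So $[\xi,\eta]$ and $v_\eta\xi-v_\xi\eta$ are bounded, as required.

Thus $\sigma_\ep$ is a conductivity for small $\ep$. We have $-\sigma_\ep\,{*d}(\tilde u/\varrho)=\{\tilde u,\varrho\}$. By Proposition \ref{M} in the Appendix, $\tilde u/\varrho$ is therefore $\sigma_\ep$-harmonic, with conjugate
\begin{equation}\label{newconj}
v+\frac\ep m\bigl([\eta,u]\,v_\xi-[\xi,u]\,v_\eta\bigr).
\end{equation}

\emph{Step 2.} The conductivities $\sigma_\ep$ and $\sigma$ have the same data.

\emph{Proof of Step 2.} Let $u=u_f$ with $f\in C_c^\infty(\Gamma_+)$, and normalize $[\xi,u]=[\eta,u]=0$ on $\Gamma_-$. On $\Gamma_+\cup\Gamma_-$ we have $\xi=\eta=0$, so $\tilde u/\varrho=f$ there. We check that $\tilde u$ vanishes continuously on the gaps.

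In case (b), both $\eta$ and $u$ vanish on the arc $\Gamma_-\cup J_1$. So $[\eta,u]=0$ on $J_1$, and hence $\tilde u=0$ on $J_1$. In case (a), (B1) gives $|u|\le C\eta$ near $0$. By (\ref{XY}) and (\ref{osc}), on $|z|=r$ we then have
$$|\tilde u-u|\le CX(r)Y(r)^2\le CY(r)\to0\quad\text{as }r\to0 .$$
The gap $J_2$ is treated in the same way, with $\xi$ and $\eta$ exchanged.

By the maximum principle, $\tilde u/\varrho$ is the $\sigma_\ep$-harmonic function with boundary values $f$. By (\ref{newconj}) its conjugate equals $v$ on $\Gamma_-$. Lemma \ref{flux} now shows that the currents on $\Gamma_-$ agree.

\subsection{Proof of Theorem \ref{T} completed}
It remains to show that the $\sigma_\ep$ are pairwise inequivalent. We now show the dependence of $m$ and $\varrho$ on $\ep$. Taking $u=\xi$, $[\xi,\xi]=0$ and $[\eta,\xi]=-[\xi,\eta]$ gives $\tilde\xi=\xi/m_\ep$. So $V_\ep=\xi/(m_\ep\varrho_\ep)$ is $\sigma_\ep$-harmonic.

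Suppose that $\varrho_\ep/\varrho_{\ep'}$ is $\sigma_{\ep'}$-harmonic. By Lemma \ref{gauge}, so is
$$Z=\frac{\varrho_\ep}{\varrho_{\ep'}}V_\ep-V_{\ep'}=V_{\ep'}\Bigl(\frac{m_{\ep'}}{m_\ep}-1\Bigr).$$
Both factors on the right vanish on $\Gamma_-$, so $Z=Z^\flat=0$ there. By Lemma \ref{flux}, the reflected quasiregular mapping with imaginary part $Z$ is constant on an arc, and hence constant. Thus $(\ep-\ep')[\xi,\eta]=0$ in $\Omega$. Since $\xi/\eta$ is not constant, $[\xi,\eta]$ does not vanish identically. So $\ep=\ep'$. \qed

\section{Examples}

\emph{Example 1.} Let $\sigma=1$ on $\HH$, $\GD=(0,\infty)$ and $\GN=(-\infty,0)$. In polar coordinates we may take $\xi=r^{-1}\sin\theta$ and $\eta=r\sin\theta$. The construction gives
$$\sigma_\ep=\Bigl(1+\frac{\ep\sin2\theta}{1+\ep(\theta-\pi-\sin\theta\cos\theta)}\Bigr)^2 .$$
Thus uniqueness can fail even when the two sets cover all but two points of the boundary. In this symmetric case the transformation reduces to a one-dimensional isospectral flow of the kind used in \cite{DKN1,DKN2}.

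\medskip
\emph{Example 2 (proof of Corollary \ref{C}).} Take $\sigma=1$ in case (b) of Subsection \ref{sep}, and put $q_\ep=\Delta\varrho/\varrho$. This is smooth and tends to $0$ in $C^\infty(\overline\Omega)$ as $\ep\to0$. It is nonzero for $\ep\ne0$, because $\sigma_\ep$ is not gauge equivalent to $1$. For $f\in C_c^\infty(\GD)$, the function $\tilde u_f$ solves $(-\Delta+q_\ep)\tilde u_f=0$ with boundary values $f$. Since $\varrho=1$ and $\tilde u_f=0$ on $\GN$, Step 2 of that subsection shows that $\tilde u_f$ and $u_f$ have the same normal derivative there. This proves the first claim.

Green's formula now gives $\int_\Omega q_\ep\tilde u_fu_h=0$ for $h\in C_c^\infty(\GN)$. As $\ep\to0$ we have $q_\ep/\ep\to\Delta(v_\eta\xi-v_\xi\eta)=4\det(\nabla\xi,\nabla\eta)$. Hence
$$\int_\Omega\det(\nabla\xi,\nabla\eta)\,u_f\,u_h=0 .$$
If the determinant vanished identically, the meromorphic function $\partial\xi/\partial\eta$ would be real, hence constant. Then $\xi$ would be an affine function of $\eta$, which the boundary values exclude. \qed

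\section{Appendix}

We verify the identity behind the double Moutard transformation in a form that does not differentiate $\sigma$. The notation is that of Subsection \ref{sep}.

\begin{proposition}\label{M}
Let $\xi,\eta,u,u'$ be $\sigma$-harmonic and suppose that $m$ has no zeros. For any choice of primitives,
$$\{\tilde u,\tilde u'\}=\{u,u'\}+d\Bigl(\frac\ep m\bigl([\eta,u][\xi,u']-[\xi,u][\eta,u']\bigr)\Bigr).$$
\end{proposition}

\begin{proof}[Proof of Proposition \ref{M}]
We may assume $\ep\ne0$. All the functions lie in $W^{1,q}_{loc}$ with $q>2$, so the product rule applies. Put $\alpha=\ep[\eta,u]/m$ and $\beta=-\ep[\xi,u]/m$, so that $\tilde u=u+\alpha\xi+\beta\eta$. Put $\vartheta=du+\alpha\,d\xi+\beta\,d\eta$, and define $\alpha',\beta',\vartheta'$ from $u'$ in the same way. From
$$dm=\ep\{\xi,\eta\},\qquad d(m\alpha)=\ep\{\eta,u\},\qquad d(m\beta)=-\ep\{\xi,u\}$$
we obtain
$$m\,d\alpha=\ep\sigma\,{*}(\eta\vartheta-\tilde u\,d\eta),\qquad m\,d\beta=-\ep\sigma\,{*}(\xi\vartheta-\tilde u\,d\xi).$$
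Hence $d\tilde u=\vartheta+\xi\,d\alpha+\eta\,d\beta=\vartheta-\tilde u\,dm/m$. It follows that $\{\tilde u,\tilde u'\}=\sigma\,{*}(\tilde u\vartheta'-\tilde u'\vartheta)$. Expanding this, with $P=\alpha'\beta-\alpha\beta'$, gives
\begin{align*}
\ep\bigl(\{\tilde u,\tilde u'\}-\{u,u'\}\bigr)&=\alpha'd(m\beta)-\beta'd(m\alpha)-\alpha\,d(m\beta')+\beta\,d(m\alpha')-P\,dm\\
&=m\,dP+P\,dm=d(mP),
\end{align*}
which is the stated identity.
\end{proof}

\end{document}
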